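\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hdim}{HDim}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\NUE}{NUE}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{Hausdorff dimension of nonergodic directions in orbit closures of rank two}
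\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider translation surfaces whose orbit closure has rank two and no rel. If the orbit closure is non-arithmetic, we prove that the nonergodic directions always have Hausdorff dimension $\frac12$. This covers every non-lattice billiard in four of the six families of quadrilaterals found by Eskin, McMullen, Mukamel and Wright. If the orbit closure is arithmetic, the dimension is $\frac12$ under a P\'erez-Marco condition on an explicit vector in $\R^4$, and in particular whenever the periods are algebraic. In the strata $\mathcal Q(3,-1^3)$ and $\mathcal Q(5,-1)$ the dimension is $0$ when the condition fails. A question of Apisa and Masur therefore has a positive answer on the non-arithmetic loci and on these two strata.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a translation surface of area one. Each direction carries an area-preserving straight-line flow. We write $\NE(X)$ for the set of directions in which this flow is not ergodic, and $\NUE(X)\supset\NE(X)$ for the set in which it is not uniquely ergodic. The same notation is used for the directional foliations of a quadratic differential. These sets have measure zero \cite{KMS}, and Masur \cite{Ma} proved that
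\begin{equation}\label{eq:masur}
\Hdim\NUE(X)\le\tfrac12 .
\end{equation}
On a lattice surface they are countable \cite{Ve}.

For almost every surface in a stratum the dimension is now known. Masur and Smillie \cite{MS} showed that it is positive in genus at least two. The value $\frac12$ was obtained in various components by Athreya and Chaika \cite{AC}, Chaika and Masur \cite{CM} and Wei \cite{Wei2}, and recently in all components by Gottlieb Fenves \cite{GF}.

Much less is known about a prescribed surface. For two equal tori glued along a horizontal slit, Cheung, Hubert and Masur \cite{CHM}, building on \cite{Ch}, proved that the dimension is $0$ or $\frac12$, according to a condition of P\'erez-Marco \cite{PM} on the length of the slit. Huang \cite{Hu} and Wei \cite{Wei} treated arbitrary slits, with best approximation denominators in place of continued fractions. Wei and Yang \cite{WY} obtained the value $\frac12$ for all non-lattice eigenforms of nonsquare discriminant in genus two. All these surfaces have orbit closures of rank one. Apisa and Masur \cite[Problem 1]{AM} asked whether $\Hdim\NUE$ is $0$ or $\frac12$ for every quadratic differential. We address this question in rank two.

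\subsection{Statement of results}
By \cite{EM,EMM}, a $\GL^+(2,\R)$-orbit closure is locally defined by real linear equations in period coordinates. Throughout the paper, $\M$ is an orbit closure of \emph{rank two with no rel}. This means that its real tangent space $T\subset H^1(X,\Sigma;\R)$, where $\Sigma$ is the set of zeros, has dimension four and maps isomorphically onto a symplectic subspace of $H^1(X;\R)$. One calls $\M$ \emph{arithmetic} if $T$ is defined over $\Q$. Examples include the Prym loci in $\mathcal H(4)$ and $\mathcal H(6)$ and the six loci of \cite{EMMW}, one of which is the gothic locus.

\begin{theorem}\label{thm:nonarith}
If $\M$ is not arithmetic, then every non-lattice surface $X\in\M$ satisfies
$\Hdim\NE(X)=\Hdim\NUE(X)=\frac12$.
\end{theorem}

In the arithmetic case a Diophantine condition appears. Let $V=T^*$. It is a quotient of $H_1(X,\Sigma;\R)$, and we write $\Lambda\subset V$ for the image of the integral classes. The space $V$ carries two alternating forms: the symplectic form $\ip\cdot\cdot$ given by intersection, and
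\[
Q(x,y)=\hol(x)\times\hol(y),
\]
where $\hol:V\to\R^2$ is the period map of $X$. If $\M$ is arithmetic, then $\Lambda$ is a lattice on which $\ip\cdot\cdot$ is rational. The alternating forms that are integral on $\Lambda$ then project to a lattice $\mathfrak L$ in the five-dimensional space $\bigwedge^2V^*/\R\ip\cdot\cdot$. The image $[Q]$ of $Q$ in this space is nonzero, since $Q$ has rank two. Choose any basis of $\mathfrak L$ in which the first coordinate of $[Q]$ is nonzero, and write
\[
[Q]=\xi\cdot(1,\alpha),\qquad \xi\in\R,\quad \alpha\in\R^4 .
\]
If $X$ is not a lattice surface then $\alpha\notin\Q^4$ (Lemma~\ref{lem:dense}). Let $q_1<q_2<\cdots$ be the best approximation denominators of $\alpha$ for the maximum norm.

\begin{theorem}\label{thm:arith}
Let $\M$ be arithmetic and let $X\in\M$ be a non-lattice surface. If
\begin{equation}\label{eq:PM}
\sum_k\frac{\log\log q_{k+1}}{q_k}<\infty,
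\end{equation}
then $\Hdim\NE(X)=\Hdim\NUE(X)=\frac12$.
\end{theorem}

The orientation double covers of the differentials in $\mathcal Q(3,-1^3)$ and $\mathcal Q(5,-1)$ form the Prym loci in $\mathcal H(4)$ and $\mathcal H(6)$. For these strata the condition is exact.

\begin{theorem}\label{thm:dichotomy}
Let $\mathfrak q$ lie in $\mathcal Q(3,-1^3)$ or $\mathcal Q(5,-1)$, and let $X$ be its orientation double cover. If $X$ is not a lattice surface and \eqref{eq:PM} holds, then $\Hdim\NE(\mathfrak q)=\Hdim\NUE(\mathfrak q)=\frac12$. Otherwise $\Hdim\NUE(\mathfrak q)=0$.
\end{theorem}

\begin{corollary}
The nonergodic directions have Hausdorff dimension $\frac12$ for
\begin{itemize}
\item[(i)] every surface with algebraic periods whose orbit closure has rank two and no rel;
\item[(ii)] every non-lattice billiard in a quadrilateral whose angles are proportional to $(1,1,1,7)$, $(1,1,2,12)$, $(1,2,2,11)$ or $(1,2,2,15)$.
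\end{itemize}
\end{corollary}
\begin{proof}
In (i) we may assume that $\M$ is arithmetic. Then $\alpha$ is algebraic, and Liouville's inequality gives $q_{k+1}\le q_k^C$ for large $k$. Since $q_k$ grows exponentially, \eqref{eq:PM} holds. In (ii), by \cite{EMMW}, the unfolding lies in a four-dimensional orbit closure of rank two whose field of definition is $\Q(\sqrt5)$ or $\Q(\sqrt2)$. Theorem~\ref{thm:nonarith} applies.
\end{proof}

We do not prove a converse to Theorem~\ref{thm:arith} for general arithmetic $\M$. Our proof of dimension $0$ only detects invariant measures whose cohomology classes lie in $T$. The question of Apisa and Masur in full generality is not settled here.

\subsection{The main ideas}
The nonergodic directions arise, as in \cite{MS}, from sequences of families of cylinders in which consecutive families are disjoint and nearly fill the surface. As in \cite{Ch,CHM}, we arrange such sequences in a tree, using a Diophantine construction at some vertices and a Liouville construction at others.

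Two facts make this possible without an explicit model of $\M$. First, the complement of a family of cylinders collapses to a lattice surface, and the possible successors of the family are given by cusps of that surface. Second, the Diophantine construction fails at a vertex only when its direction is very close to one of these cusps. If this happens at a vertex and at a bounded number of its descendants, the resulting near-coincidences force $[Q]$ to be close to a rational point. In a non-arithmetic locus they are inconsistent, which explains why Theorem~\ref{thm:nonarith} has no hypothesis. In an arithmetic locus they produce a good approximation of $\alpha$, and the quality of that approximation bounds the time spent in the Liouville construction.

\subsection{Outline of the paper}
Section~\ref{s:prelim} describes pairs of disjoint families of cylinders, using results of Wright, Mirzakhani--Wright and Chen--Wright. Section~\ref{s:zero} proves the dimension $0$ statement, and the later sections do not depend on it. Section~\ref{s:two} gives the two constructions and Section~\ref{s:transition} governs the passage between them. The tree is built in Section~\ref{s:half}.

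\section{Preliminaries}\label{s:prelim}
We regard $\M$ as an immersed orbifold and always work on one branch. The period map gives local coordinates on $\M$ with values in $\operatorname{Hom}(V,\R^2)$. For $h\in\operatorname{Hom}(V,\R^2)$ put $Q_h(x,y)=h(x)\times h(y)$. If $a_1,b_1,a_2,b_2$ is a symplectic basis of $V$, the area is
\[
\Area(h)=Q_h(a_1,b_1)+Q_h(a_2,b_2).
\]
Constants implied by $\lesssim$ and $\asymp$ may depend on $\M$ and on the given surface $X$.

\subsection{Cylinders and splittings}
Two cylinders on $Y\in\M$ are \emph{$\M$-parallel} if their core curves are proportional in $V$. A maximal collection of such cylinders is a \emph{class}. A \emph{core} is the element $v\in V$ represented by an oriented core curve, with the cylinder understood. We write $|v|$ for its length, $\C_v$ for the class of the cylinder, and $A(v)$ for the area of $\C_v$. A \emph{crossing} of $v$ is a saddle connection $e$ that crosses this cylinder once and lies in its closure, oriented so that $Q(v,e)>0$.

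\begin{theorem}\label{thm:known}\leavevmode
\begin{itemize}
\item[(i)] \cite{Wr2} Shearing or stretching all cylinders of a class simultaneously produces a surface in $\M$. Some surface in $\M$ has two disjoint classes.
\item[(ii)] \cite{MW} The ratios of circumferences of $\M$-parallel cylinders take finitely many values.
\item[(iii)] \cite{MW}, \cite[Theorem 1.2]{CW} Let $Y_n\in\M$ converge, in the partial compactification of \cite{MW}, to a possibly disconnected surface $Y_\infty$ of finite area with marked points. The closure of $\M$ meets the stratum of $Y_\infty$ in a $\GL^+(2,\R)$-invariant algebraic variety that is locally a finite union of linear subspaces. Along a subsequence, the collapse maps $Y_n\to Y_\infty$ identify one of these subspaces with the part of $T_{Y_n}\M$ that annihilates the collapsed homology classes.
\end{itemize}
\end{theorem}

Let the cylinders of $\C_v$ have heights $h_i$ and core curves $\gamma_i$, so that $\gamma_i=r_iv$ in $V$ with $r_i>0$. By (i), the functional $x\mapsto\sum h_i(\gamma_i\cdot x)$ belongs to $T$. Hence
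\begin{equation}\label{eq:twist}
\sum_i h_i\,(\gamma_i\cdot x)=\Big(\sum_i h_ir_i\Big)\ip vx\qquad\text{for all }x\in H_1(Y,\Sigma;\R).
\end{equation}
This has three consequences.
\begin{itemize}
\item A saddle connection or core $x$ crosses a cylinder of $\C_v$ if and only if $\ip vx\ne0$, because all its crossings have the same sign.
\item Taking for $x$ the crossings of the various cylinders, we see that the ratios $h_i/h_j$ are locally constant on $\M$ and that $A(v)=Q(v,e)/\ip ve$. The symplectic plane $U_v=\operatorname{span}(v,e)$ depends only on the class. We put $W_v=U_v^\perp$.
\item There are no three disjoint classes. Their cores would be independent in $V$, as one sees by pairing with crossings, and would span an isotropic subspace.
\end{itemize}

\begin{definition}
A \emph{splitting} is a pair of cores $(v,v')$ with $\ip v{v'}=0$ and $Q(v,v')\ne0$. Its \emph{cost} is $|Q(v,v')|$.
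\end{definition}

Splittings exist on an open subset of $\M$, by perturbing the surface in Theorem~\ref{thm:known}(i). Let $e,e'$ be crossings of $v,v'$. The classes $\C_v$ and $\C_{v'}$ are disjoint, so $v'\in W_v$ and $v\in W_{v'}$. There are also unique numbers $b,b'$ with
\begin{equation}\label{eq:b}
e+bv'\in W_{v'},\qquad e'+b'v\in W_v .
\end{equation}
Computing the area in the decompositions $U_v\oplus W_v$ and $U_{v'}\oplus W_{v'}$ gives, for every linear map $h$,
\begin{equation}\label{eq:area}
\Area(h)=\frac{Q_h(v,e)}{\ip ve}+\frac{Q_h(v',e')}{\ip{v'}{e'}}+\kappa\,Q_h(v,v'),
\qquad \kappa=\frac b{\ip ve}=-\frac{b'}{\ip{v'}{e'}} .
\end{equation}
For $h=\hol$, the last term is the area of the complement of $\C_v\cup\C_{v'}$. It is positive, because $Y\setminus\Sigma$ is connected and non-parallel cylinders cannot share a boundary saddle connection. In particular $bb'\ne0$.

Suppose that $h$ makes all three terms in \eqref{eq:area} positive. Then $h$ is the period map of a surface $Y_h\in\M$, obtained from $Y$ by applying an element of $\GL^+(2,\R)$ and then shearing and stretching the two classes. We say that the splittings $(v,v')$ of all the surfaces $Y_h$ have the same \emph{type}.

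\begin{lemma}\label{lem:finite}
There are finitely many types. In particular $b$, $b'$, $\kappa$ and $\ip ve$ take finitely many values.
\end{lemma}
\begin{proof}
We may assume that $v$ and $v'$ belong to the tallest cylinders of their classes. Each type has a representative of area one in which these two cylinders are untwisted $r\times r$ squares, with $v$ horizontal and $v'$ vertical. Let $Y_n$ be a sequence of such representatives, with sides $r_n\le1$, and assume that $r_n\to r$. By Theorem~\ref{thm:known}(ii), all cylinders in the two classes have circumference $\asymp r_n$ and height at most $r_n$.

We claim that no cylinders on $Y_n$ have circumference tending to $0$ and height bounded below. Let $x$ be the core of such a cylinder. If $r=0$, the cores of the two classes are too short to cross it. If $r>0$, the cores of $\C_x$ are too short to cross the two squares. In both cases \eqref{eq:twist} gives $\ip xv=\ip x{v'}=0$. Then $\C_x$ is a third disjoint class, which is impossible.

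Therefore a subsequence converges to a surface $Y_\infty$ of area one, and the collapsed regions have diameter tending to $0$. By Theorem~\ref{thm:known}(iii), the periods of $Y_\infty$ pull back to nonzero linear maps $h_n:V\to\R^2$. Suppose that $s_n$ are saddle connections or cores with $\hol(s_n)\to\zeta$. Their images on $Y_\infty$ lie in finitely many homology classes and have periods tending to $\zeta$. So $h_n(s_n)=\zeta$ for large $n$.

Applying this to the basis $v,e,v',e'$ gives $h_n=(r/r_n)\hol$. Hence $r>0$. Applying it again shows that no saddle connection has length tending to $0$. So $Y_n$ converges to $Y_\infty$ in the stratum, with proportional periods and equal area, and $Y_n=Y_\infty$ for large $n$. One surface has only finitely many cores of length at most $1$. The lemma follows.
\end{proof}

\subsection{The lattice surface attached to a core}
Let $(v,v')$ be a splitting of a surface $Y$ of area one. For $0\le t\le1$ let $h^t$ equal $t\hol$ on $U_v$ and $\hol$ on $W_v$. For $t>0$ all three terms of \eqref{eq:area} are positive, so $Y^t=Y_{h^t}$ is defined. This path is determined by its periods, so it does not depend on $v'$.

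As $t\to0$, the class $\C_v$ shrinks to points and the complement of $\C_v\cup\C_{v'}$ collapses onto the boundary of $\C_{v'}$. The limit $Z_v$ is a possibly disconnected surface with marked points, of area $1-A(v)$, whose periods are given by $h^0$. We identify its plane of holonomy vectors with $W_v$ by means of $\hol$. Let $\Pi_v\subset W_v$ be the set of holonomies of oriented core curves on $Z_v$. Note that $v'\in\Pi_v$, and that $e'+b'v$ is a crossing of $v'$ on $Z_v$.

\begin{proposition}\label{prop:lattice}
The stabilizer $\Gamma_v$ of $Z_v$ in $\SL(2,\R)$ is a lattice, and up to $\GL^+(2,\R)$ only finitely many surfaces $Z_v$ occur. There is $c_0>0$ such that every $z\in\Pi_v$ with $|Q(v,z)|\le c_0(1-A(v))$ is a core on $Y$. Moreover:
\begin{itemize}
\item[(i)] if $Q(v,z)\ne0$, then $(v,z)$ is a splitting;
\item[(ii)] if $Q(v,z)=0$, then $\C_v$ and $\C_z$ fill $Y$, and the cylinders of $\C_z$ have the same moduli as the corresponding cylinders of $Z_v$.
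\end{itemize}
\end{proposition}
\begin{proof}
The plane $U_v$ is collapsed. By Theorem~\ref{thm:known}(iii), $Z_v$ lies in an invariant algebraic variety of complex dimension two, which must be its orbit. So $\mathbb H/\Gamma_v$ is an algebraic curve and $\Gamma_v$ is a lattice. The type of $(v,v')$ determines $Z_v$ up to a linear map, so finiteness follows from Lemma~\ref{lem:finite}.

For small $t$, the cylinder of $Z_v$ with holonomy $z$ persists on $Y^t$, and its core curve avoids $\C_v$. By \eqref{eq:twist} this curve is orthogonal to $v$ and to $e$. It therefore represents the element $z$ of $W_v$.

If $Q(v,z)\ne0$, then $(v,z)$ is a splitting of $Y^t$ for small $t$. For this splitting and $h=h^t$, the terms of \eqref{eq:area} are
\[
t^2A(v),\qquad 1-A(v)-t|\kappa Q(v,z)|,\qquad t|\kappa Q(v,z)| .
\]
If $c_0$ is small, Lemma~\ref{lem:finite} shows that they are positive for all $t\in(0,1]$. So the splitting persists along the whole path, and (i) follows.

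If $Q(v,z)=0$, apply (i) to nearby surfaces on which $Q(v,z)\ne0$ and pass to the limit. Since $b'$ is bounded, \eqref{eq:b} shows that the heights of the cylinders of $\C_z$ converge to the heights on $Z_v$. Their total area tends to $1-A(v)$.
\end{proof}

Each component of $Z_v$ is a lattice surface relative to its marked points. We will use the following standard properties of such surfaces \cite{Ve,KS,SW}. The constants are uniform when $\frac14\le A(v)\le\frac34$.
\begin{itemize}
\item[(L1)] Parallel elements of $\Pi_v$ have comparable lengths, and non-parallel ones satisfy $|Q(z,z')|\gtrsim1$. For each $K$, the pairs with $0<|Q(z,z')|\le K$ form finitely many $\Gamma_v$-orbits. So do the pairs consisting of a core and a crossing.
\item[(L2)] There is an integer $m\ge1$, depending only on $\M$, with the following property. Each $w\in\Pi_v$ is fixed by a parabolic element $P_w\in\Gamma_v$ that acts as a multitwist and sends a crossing $f$ of $w$ to $f+mw$. Thus $P_wz=z+m\,Q(w,z)\,w/Q(w,f)$, where $Q(w,f)\asymp1$.
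\item[(L3)] The directions of $\Pi_v$ are the saddle connection directions of $Z_v$. Their cross-ratios lie in a fixed number field.
\item[(L4)] If $g\in\SL(2,\R)$ and $g\Pi_v$ has no vector shorter than $\rho$, then it contains two non-parallel vectors of length at most $C(\rho)$.
\end{itemize}
We call $v$ \emph{rational} if all the cross-ratios in (L3) are rational. In that case every $P_w$ has a rational matrix in any basis of $W_v$ in which the directions of $\Pi_v$ are rational. Indeed, it is a real multiple of a rational matrix and has trace $2$. If $\M$ is arithmetic, then every $v$ is rational, because $\Pi_v\subset\Lambda$.

\subsection{Best approximations}
Write $\|q\alpha\|$ for the distance from $q\alpha$ to $\Z^4$ in the maximum norm. Then $q_1=1$, and $q_{k+1}$ is the least $q$ with $\|q\alpha\|<\|q_k\alpha\|$. The sequence $q_k$ grows at least exponentially \cite{La}, and
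\begin{equation}\label{eq:best}
\frac1{2q_{k+1}}\le\|q_k\alpha\|\lesssim q_{k+1}^{-1/4}.
\end{equation}

\begin{lemma}\label{lem:dense}
A non-lattice surface $X\in\M$ has dense orbit in $\M$. If $\M$ is arithmetic, its vector $\alpha$ is not in $\Q^4$.
\end{lemma}
\begin{proof}
A smaller orbit closure has no rel, so its dimension is even and equals two. It is then a closed orbit, and $X$ is a lattice surface by Smillie's theorem (see \cite{SW}). If $\alpha\in\Q^4$, then $[Q]\in\beta\mathfrak L$ for some $\beta\ne0$. This condition defines a proper closed $\SL(2,\R)$-invariant subset of the unit area locus of $\M$, so the orbit is not dense.
\end{proof}

\section{Hausdorff dimension $0$}\label{s:zero}
Let $\mathfrak q$ and $X$ be as in Theorem~\ref{thm:dichotomy}, and let $\tau$ be the covering involution. The surface $X$ has a single zero, $T$ is the anti-invariant cohomology, and $V$ is the anti-invariant homology.

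\begin{theorem}\label{thm:zero}
If $X$ is not a lattice surface and the series \eqref{eq:PM} diverges, then $\Hdim\NUE(\mathfrak q)=0$.
\end{theorem}

Discarding countably many directions, consider a direction in $\NUE(\mathfrak q)$ without saddle connections, and rotate it to be vertical. Write $\hol=(\rho,\lambda)$, so that $\rho$ is the class of the Lebesgue transverse measure.

Divide the finitely many ergodic transverse measures of $\mathfrak q$ into two nonempty groups. Lifting and adding, we get mutually singular $\tau$-invariant transverse measures $\mu^+,\mu^-$ on $X$ with $\rho\lesssim\mu:=\mu^++\mu^-$. We normalize them so that each gives area $\frac12$. They have full support and no atoms. Using $\mu$ as horizontal coordinate and keeping the vertical coordinate, we obtain a surface $X'\in\M$ of area one with periods $(\mu,\lambda)$.

Put $\phi=\mu^+-\mu^-\in T$. Then $\phi=\chi\mu$, where $\chi=\pm1$ is invariant under $\tau$ and under the vertical flow, and has mean zero on $X'$. For a core $v$ on $X'$ put
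\[
c(v)=\phi(v)/\mu(v).
\]
This number depends only on the class of $v$. Let $g_t=\operatorname{diag}(e^t,e^{-t})$.

\subsection{Expansion of a direction into splittings}
\begin{lemma}\label{lem:pieces}
Every sequence $t_n\to\infty$ has a subsequence along which $Y_n=g_{t_n}X'$ has one or two classes whose cores have length tending to $0$ and whose area is bounded below. Each has area tending to $\frac12$ and $|c|\to1$. If there are two, they are disjoint and their values of $c$ have opposite signs.
\end{lemma}
\begin{proof}
We use the standard thick--thin compactness (see \cite[Theorem 10]{EKZ}). Along a subsequence, $Y_n$ is the union of three parts:
\begin{itemize}
\item a part converging to a closed surface $Y_\infty$, which may be empty or disconnected;
\item finitely many cylinders whose circumferences tend to $0$ and whose areas are bounded below;
\item a set whose area tends to $0$.
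\end{itemize}
Call the classes of these cylinders \emph{short}. They are pairwise disjoint, by Theorem~\ref{thm:known}(ii) and \eqref{eq:twist}. So there are at most two of them.

A horizontal segment of bounded length on $Y_n$ has length tending to $0$ on $X'$. By Lebesgue's density theorem, for all points $x$ outside a set of area $o(1)$, the mean of $\chi$ on every horizontal segment of bounded length centered at $x$ is $\chi(x)+o(1)$. Since $\chi$ is constant on vertical segments, it is asymptotically constant on embedded rectangles of fixed size. It is therefore asymptotically constant on each component of $Y_\infty$.

Now consider one of the cylinders above, with core $v$. A horizontal segment of length $e^{t_n}|\mu(v)|$ inside it meets each vertical segment crossing it exactly once. So the mean of $\chi$ on this segment is $c(v)$. Most points of the cylinder are centers of such segments. Hence $|c(v)|\to1$, and $\chi$ is asymptotically equal to $c(v)$ on the class.

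The anti-invariant homology $H$ of $Y_\infty$ embeds in $V$ as a symplectic subspace orthogonal to the short classes. If $Y_\infty$ is nonempty, then $\dim H\ge2$, so there is at most one short class.

Suppose that $\chi$ takes both values on $Y_\infty$. Then $dx$, $dy$ and $\chi\,dx$ are independent anti-invariant classes on $Y_\infty$, so $H=V$. But $Y_\infty$ is disconnected, so $Y_n$ has a saddle connection whose length tends to $0$. It is a closed loop with nonzero holonomy, and it is orthogonal to $H$. This is a contradiction.

Counting $Y_\infty$ as one piece, we have at most two pieces, and $\chi$ is asymptotically constant on each. Since $\chi$ has mean zero, there are exactly two, with areas tending to $\frac12$ and opposite signs. At least one of them is a short class.
\end{proof}

Represent each class on $X'$ of area greater than $\frac25$ by its longest core, oriented upwards. At time $t$ choose one of these cores that is shortest on $g_tX'$, and let $\ell(t)$ be its length. By Lemma~\ref{lem:pieces}, $\ell(t)\to0$.

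The squared length of $v$ at time $t$ is $e^{2t}\mu(v)^2+e^{-2t}\lambda(v)^2$, and $\mu(v)\ne0$. So the chosen cores form an infinite sequence $v_1,v_2,\dots$, in which $v_j$ and $v_{j+1}$ have equal length at a time $t_j\to\infty$. Writing $\mu_j=\mu(v_j)$ and $\lambda_j=\lambda(v_j)$, we have $|\mu_{j+1}|<|\mu_j|$ and $\lambda_{j+1}>\lambda_j$.

By Lemma~\ref{lem:pieces}, $(v_j,v_{j+1})$ is a splitting of $X'$ for large $j$, and $A(v_j)\to\frac12$. After shifting the index, $c(v_j)=(-1)^j+o(1)$. Put
\[
d_j=|\mu_j|\lambda_{j+1}\le\ell(t_j)^2 .
\]
The next lemma plays the role of the theorem of Cheung and Eskin \cite{CE} for slit tori.

\begin{lemma}\label{lem:summable}
We have $\lambda_j/\lambda_{j+1}\to0$ and $\sum d_j<\infty$.
\end{lemma}
\begin{proof}
The vectors $v_{j-1}$ and $v_{j+1}$ are non-parallel elements of $\Pi_{v_j}$. By (L1), $|\mu_{j-1}|\lambda_{j+1}\gtrsim1$. Hence $\lambda_j/\lambda_{j+1}\lesssim d_{j-1}\to0$.

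Apply \eqref{eq:area} to the splitting $(v_j,v_{j+1})$ and the linear map $h=(\phi,\lambda)$. Here $\Area(h)=\int\chi=0$. Let $m_j=Q_h(v_j,e_j)/\ip{v_j}{e_j}$, which does not depend on the crossing $e_j$. At time $t_j$ we can choose $e_j$ of length $\lesssim1/\ell(t_j)$. Since $|\phi|\le|\mu|$ on straight segments, the sequence $m_j$ is bounded.

Positivity of the last term of \eqref{eq:area} on $X'$ shows that the constant $\kappa_j$ of the splitting has the sign of $\mu_j$. Therefore
\[
m_j+m_{j+1}=-\kappa_j\big(c(v_j)\mu_j\lambda_{j+1}-c(v_{j+1})\mu_{j+1}\lambda_j\big)
=-|\kappa_j|\,d_j\big((-1)^j+o(1)\big).
\]
So the bounded sequence $(-1)^jm_j$ is eventually increasing, with increments $\asymp d_j$.
\end{proof}

\subsection{Liouville directions}
Fix a norm $\|\cdot\|_V$ on $V$. Let $E_N$ be the set of directions that lie within $\|x\|_V^{-N}$ of the direction of $\hol(x)$ for infinitely many $x\in\Lambda$ with $\hol(x)\ne0$. Since $\Lambda$ has rank four, $\Hdim E_N\le4/N$.

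\begin{proof}[Proof of Theorem~\ref{thm:zero}]
It suffices to show that our direction lies in every $E_N$. Suppose that it is not in $E_N$, where $N\ge2$.

Let $s_j=\rho(v_j)/\lambda_j$. We have $\|v_j\|_V\lesssim\lambda_j$. Also $|\rho(v_j)|\lesssim|\mu_j|$, because $v_j$ is transverse to the vertical foliation. Hence, for large $j$,
\[
\lambda_j^{-N}\lesssim|s_j|\le\frac1{\lambda_j\lambda_{j+1}},\qquad
\lambda_{j+1}\le\lambda_j^N,\qquad |Q(v_j,v_{j+1})|\lesssim d_j,
\]
where $Q$ is computed on $X$.

Given a large $j$, let $j'$ be the first index with $\lambda_{j'}\ge\lambda_j^N$. Then $|s_j-s_{j'}|\gtrsim\lambda_j^{-N}$. Since $s_i-s_{i+1}=Q(v_i,v_{i+1})/(\lambda_i\lambda_{i+1})$, some $i$ with $j\le i<j'$ satisfies
\begin{equation}\label{eq:nottiny}
|Q(v_i,v_{i+1})|\ge\lambda_i^{-N-1}.
\end{equation}
So for every large $R$ there is an index $i$ satisfying \eqref{eq:nottiny} with $R\le\lambda_i\le R^{N^2}$.

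Suppose that $i$ satisfies \eqref{eq:nottiny} and that $q_k\le\lambda_i\le q_{k+1}^{1/(20N)}$, with $k$ large. Since $\ip{v_i}{v_{i+1}}=0$, every element of $\mathfrak L$ takes a well-defined integer value on this pair. By \eqref{eq:best}, the number $q_kQ(v_i,v_{i+1})/\xi$ is within $O(q_{k+1}^{-1/4}\lambda_i^{2N})$ of an integer. This error is $o(\lambda_i^{-N-1})$, so the integer is nonzero. Hence $d_i\gtrsim1/q_k$.

For each $k$ there are $\gtrsim\log\log q_{k+1}-\log\log q_k-O(1)$ such indices, and different $k$ give different indices. The series $\sum(1+\log\log q_k)/q_k$ converges, because $q_k$ grows exponentially. So the divergence of \eqref{eq:PM} gives $\sum d_i=\infty$, contradicting Lemma~\ref{lem:summable}.
\end{proof}

\section{Two constructions of children}\label{s:two}
From now on $\M$ is arbitrary and $X\in\M$ is a non-lattice surface of area one. Fix $\eta\in(0,\frac1{10})$.

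A \emph{step of level $\delta$} is a splitting $(u,v)$ of $X$ with $|u|\le|v|$ whose cost lies between $K^{-1}\delta$ and $K\delta$. Only finitely many values of $K$ will occur, and constants may depend on them. We always assume that
\begin{equation}\label{eq:standing}
\delta\le\delta_0,\qquad |v|^\eta\ge\delta^{-C_0},\qquad \tfrac14\le A(v)\le\tfrac34,
\end{equation}
where $\delta_0$ is small and $C_0$ is large in terms of all other constants.

Choose a crossing $e$ of $v$ with $|e|\le2|v|$. Note that $Q(v,e)\asymp1$. For $z\in W_v$ put
\[
x(z)=Q(v,z),\qquad y(z)=\frac{Q(z,e)}{Q(v,e)}.
\]
Then $\hol z=y(z)\hol v+x(z)\hol e/Q(v,e)$. It follows that
\[
|z|=\big(|y(z)|+O(|x(z)|)\big)|v|,\qquad Q(z,z')=y(z)x(z')-x(z)y(z').
\]
By Proposition~\ref{prop:lattice}, every $z\in\Pi_v$ with $|x(z)|\asymp\delta$ and $|z|\ge|v|$ gives a step $(v,z)$ of level $\delta$. We call such a $z$ a \emph{child} of $v$.

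\begin{definition}
The core $v$ is \emph{blocked} at level $\delta$ if some $w\in\Pi_v$ satisfies
\[
|x(w)|\le|v|^{-3\eta},\qquad |y(w)|\le1/\delta .
\]
By (L1), all such $w$ are parallel. We choose one with $|x(w)|$ minimal, call it the \emph{partner} of $v$, and put $\eps(v)=|x(w)|$.
\end{definition}

\subsection{The Diophantine construction}
\begin{lemma}\label{lem:dio}
Suppose that $v$ is not blocked, and let $L=|v|^{3\eta}$. Then $v$ has $\gtrsim\delta L$ pairwise non-parallel children $z$ with $|x(z)|\asymp\delta$ and $|z|\asymp L|v|$. The constants do not depend on $K$.
\end{lemma}
\begin{proof}
For $t$ in $J=[L/\delta,2L/\delta]$ consider the area-preserving map
\[
a_t(z)=\big(\delta(y(z)-tx(z)),\ x(z)/\delta\big).
\]
For each $z\in\Pi_v$, the first coordinate has absolute value at least $\frac13$ somewhere on $J$. If $|x(z)|>1/L$, this holds because it varies by more than $1$. Otherwise $|y(z)|>1/\delta$, and it holds at an endpoint.

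We now apply the usual non-divergence argument, with the maximum norm. Fix a small $\rho_1<\frac13$, and in each direction of $\Pi_v$ take a shortest vector $z$. By (L1), the intervals $\{t\in J:\|a_t(z)\|<\rho_1\}$ are pairwise disjoint. The first coordinate is affine in $t$ and reaches $\pm\rho_1$ at an end of each nonempty interval. So $\|a_t(z)\|<\rho$ holds on a proportion $O(\rho/\rho_1)$ of that interval. For a suitable constant $\rho$, the set $a_t(\Pi_v)$ therefore has no vector shorter than $\rho$ for half of the $t\in J$.

For each such $t$, (L4) and (L1) give $z\in\Pi_v$ with $|x(z)|\asymp\delta$ and $|y(z)-tx(z)|\lesssim1/\delta$. Then $|y(z)|\asymp L$ and $|y(z)/x(z)-t|\lesssim\delta^{-2}$. So $\gtrsim\delta^2|J|=\delta L$ different directions occur.
\end{proof}

\subsection{The Liouville construction}
Let $(u,v)$ be a step of level $\delta$, and suppose that $v$ is blocked with partner $w$. We have $u\in\Pi_v$ and $|y(u)|\lesssim1$. Since $|x(w)|$ is much smaller than $|x(u)|$, the vectors $u$ and $w$ are not parallel. From $1\lesssim|Q(u,w)|=|x(u)y(w)|+o(1)$ we obtain
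\begin{equation}\label{eq:partner}
|Q(u,w)|\asymp1,\qquad |y(w)|\asymp1/\delta .
\end{equation}
Put $\tilde w=P_wu-u$. By (L2), it is a multiple of $w$ of comparable length, and $u_n=u+n\tilde w$ lies in $\Pi_v$ for all $n\in\Z$. By (L1), when $\Pi_v$ is written in the basis $(\tilde w,u)$, it is one of finitely many subsets of $\R^2$.

For a child $z$ of $v$ define
\[
\psi(z)=-\frac{Q(z,e)}{Q(z,v)}=Q(v,e)\,\frac{y(z)}{x(z)} .
\]
This number determines whether $z$ can itself be blocked.

\begin{lemma}\label{lem:slope}
There is a set $S$ of real algebraic numbers, consisting of finitely many cosets of $m\Z$, such that every blocked child $z$ of level $\delta$ satisfies
\[
\dist(\psi(z),S)\lesssim\eps(z)/\delta .
\]
If $z$ is rational, $S$ may be replaced by $S\cap\Q$.
\end{lemma}
\begin{proof}
By \eqref{eq:b}, the vectors $v$ and $e+bz$ are a core and a crossing on $Z_z$. In this basis of $W_z$, the set $\Pi_z$ is one of finitely many discrete sets, each invariant under $(a,c)\mapsto(a+mc,c)$.

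Write the partner of $z$ as $p=av+c(e+bz)$. By \eqref{eq:partner}, $|Q(v,p)|\asymp1$, so $|c|\asymp1$. The possible slopes $a/c$ therefore form a finite union $S$ of cosets of $m\Z$. The slopes $\infty,0,1$ are saddle connection directions on $Z_z$. So by (L3), $a/c$ is algebraic, and it is rational if $z$ is. Finally,
\[
Q(z,p)=c\,Q(z,v)\big(a/c-\psi(z)\big).\qedhere
\]
\end{proof}

The next lemma compares three twists at a time, a device also used in \cite{WY}.

\begin{lemma}\label{lem:liou}
Let $(u,v)$ be a step of level $\delta$ with $v$ blocked, and let $N=\lfloor|v|^\eta\rfloor$. Then $v$ has $N$ pairwise non-parallel children $z$ with
\[
|x(z)|=|x(u)|+O(|v|^{-2\eta}),\qquad |z|\asymp N|v|/\delta,
\]
each of which is either not blocked or satisfies $\eps(z)/|z|\ge\eps(v)/|v|$.
\end{lemma}
\begin{proof}
The vectors $u_n$ with $N\le n<4N$ are pairwise non-parallel and satisfy the two displayed estimates. As a function of a real variable $n$ in this range,
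\[
\psi(u_n)=Q(v,e)\,\frac{y(u)+ny(\tilde w)}{x(u)+nx(\tilde w)}
\]
has a second derivative of constant sign and of absolute value
\[
\frac{2\,|Q(v,e)\,x(\tilde w)\,Q(\tilde w,u)|}{|x(u_n)|^3}\asymp\frac{\eps(v)}{\delta^3}.
\]
So for $N\le n<2N$ the number $\psi(u_n)-2\psi(u_{n+N})+\psi(u_{n+2N})$ has absolute value $\asymp N^2\eps(v)/\delta^3$. By \eqref{eq:standing}, this is as small as we please.

The set $\{\sigma_1-2\sigma_2+\sigma_3:\sigma_i\in S\}$ is a finite union of cosets of $m\Z$, so it has no small nonzero elements. Hence one of the three vectors $z=u_n,u_{n+N},u_{n+2N}$ satisfies $\dist(\psi(z),S)\gtrsim N^2\eps(v)/\delta^3$. If this $z$ is blocked, Lemma~\ref{lem:slope} gives $\eps(z)\gtrsim N^2\eps(v)/\delta^2$, which implies the required inequality. The $N$ triples are disjoint.
\end{proof}

\section{Transition between the constructions}\label{s:transition}
Lemma~\ref{lem:liou} increases $\eps$ until the Diophantine construction becomes available. To use it we need a starting point at which $\eps$ is not too small. This section provides one.

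\subsection{A criterion for arithmeticity}
\begin{lemma}\label{lem:arith}
Let $(v,z)$ be a splitting in which $v$ and $z$ are rational and $bb'\in\Q$. Then $\M$ is arithmetic.
\end{lemma}
\begin{proof}
Let $e,e'$ be crossings of $v,z$ and put $f=e'+b'v$. For a large integer $n$ define $h$ on a basis of $V$ by
\[
h(v)=(1,0),\quad h(e+bz)=(0,n),\quad h(bz)=(0,1),\quad h(bf)=(-n,0).
\]
Then $h(e)=(0,n-1)$ and $h(be')=(-n-bb',0)$. All terms of \eqref{eq:area} are positive, so $Y_h$ is defined.

Consider $Z_v$ for the surface $Y_h$. Its saddle connections $z$, $f$ and $z+f$ have rational slopes. Since $v$ is rational, all its saddle connections have rational slopes. The vector $f$ is horizontal, so $Z_v$ is horizontally periodic. Its horizontal cylinders have rational moduli, because a Dehn twist changes the inverse slope of a crossing by the inverse modulus.

By Proposition~\ref{prop:lattice}(ii), $Y_h$ is filled by $\C_v$ and by horizontal cylinders with these moduli. The cylinder of $v$ has modulus $n-1$. The ratios of the moduli in $\C_v$ are the same as on $Z_z$, so they are rational by (L2). Thus all horizontal moduli of $Y_h$ are rational.

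The same argument applies to the vertical direction, where the cylinder of $z$ has modulus $n+bb'\in\Q$. As in Thurston's construction \cite{Th}, the Veech group of $Y_h$ contains two non-commuting rational parabolic matrices, and hence a hyperbolic element with rational trace. So the holonomy field of $Y_h$ is $\Q$ \cite{KS}. This field contains the field of definition of $\M$ \cite[Theorem 1.1]{Wr1}.
\end{proof}

\subsection{Test children}
Let $(u,v)$ be a step of level $\delta$ with $v$ blocked. We select a bounded number of elements of $\Pi_v$, in a way that depends only on the expression of $\Pi_v$ in the basis $(\tilde w,u)$. We always take $u+\tilde w$ and $u+2\tilde w$, and then add the following.
\begin{itemize}
\item If $v$ is not rational, we add one element $a\tilde w+cu$ with $a/c$ irrational.
\item If $v$ is rational, we add elements $\tilde w+cu$ for distinct positive rationals $c$, more of them than there are possible pairs $(b,b')$. Such elements are obtained by applying powers of $P_u$ to $u+\tilde w$.
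\end{itemize}
By \eqref{eq:partner}, all these are children of level $\delta$ and of length $\asymp|v|/\delta$. We call them the \emph{test children} of $v$.

\begin{proposition}\label{prop:test}
Let $(u,v)$ be a step of level $\delta$ with $\frac13\le A(v)\le\frac23$. By passing to a test child at most three times, one can reach a core $z$ such that either
\begin{itemize}
\item[(i)] $z$ is not blocked at level $\delta$, or
\item[(ii)] $\M$ is arithmetic, $z$ is blocked, and $\eps(z)\gtrsim|v|^{-3}\min_{1\le q\le C/\delta}\|q\alpha\|$.
\end{itemize}
\end{proposition}
\begin{proof}
Suppose that $v$ and its test descendants of the first three generations are all blocked. Let $\eps$ be the largest of their values $\eps(\cdot)$. Then $\eps\le|v|^{-3\eta}\le\delta^{3C_0}$. Call a real number \emph{almost rational} if it is within $\eps\delta^{-C}$ of $D^{-1}\Z$. The constants $C$ and $D\in\Z$ may increase from line to line, but they do not depend on $C_0$.

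\emph{Step 1: the cores of generation at most two are rational.} The argument is the same for all of them, so we write it for $v$. Put
\[
\beta=Q(u,v),\qquad s=-Q(\tilde w,e)/\beta,\qquad s_0=-Q(u,e)/\beta .
\]
Then $|\beta|\asymp\delta$, and $|s|\asymp\delta^{-2}$ by \eqref{eq:partner}. A test child $z=a\tilde w+cu$ has $Q(z,v)=c\beta+O(\eps)$. By Lemma~\ref{lem:slope},
\begin{equation}\label{eq:tests}
\dist\big((a/c)s+s_0,\ S\big)\lesssim\eps\delta^{-3}.
\end{equation}
Suppose that $v$ is not rational, and put $\omega=a/c-1$, where $a/c$ is the irrational slope among the test children. Subtracting instances of \eqref{eq:tests}, we find $\sigma_1,\sigma_2\in S-S$ with
\[
|s-\sigma_1|\lesssim\eps\delta^{-3},\qquad|\omega\sigma_1-\sigma_2|\lesssim\eps\delta^{-3}.
\]
Since $\omega$ is irrational, the equation $\omega\sigma_1=\sigma_2$ has at most one solution in each pair of cosets of $m\Z$. As $|\sigma_1|\asymp\delta^{-2}$ is large, $\omega\sigma_1-\sigma_2\ne0$. This number lies in a fixed number field and has height at most $\delta^{-C}$. By Liouville's inequality its absolute value is at least $\delta^C$. This contradicts $\eps\le\delta^{3C_0}$.

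\emph{Step 2: four almost rational values of $Q$.} By Step 1 we may use $S\cap\Q$ in \eqref{eq:tests}. The children $u+\tilde w$ and $u+2\tilde w$ then show that $s$ and $s_0$ are almost rational. Also $Q(\tilde w,v)/\beta=O(\eps/\delta)$. Hence
\begin{equation}\label{eq:mixed}
Q(z_1,z_2)/\beta\ \text{ is almost rational for }z_1\in\{v,e\},\ z_2\in\{u,\tilde w\}.
\end{equation}
The same statement holds for the step $(v,z)$, for each test child $z$ of $v$.

\emph{Step 3: a fifth value.} Take a test child $z=\tilde w+cu$ with $c$ rational. Let $e'$ be its chosen crossing and $p$ its partner, and put $\tilde p=P_pv-v$.

In the basis $(v,e+bz)$ the coordinates of $\tilde p$ are rational, because $z$ is rational. By the proof of Lemma~\ref{lem:slope}, they have bounded denominators, the first is $O(\delta^{-2})$, and the second has absolute value $\asymp1$. We can therefore express $e+bz$ in terms of $v$ and $\tilde p$ and apply \eqref{eq:mixed} to the step $(v,z)$. Since $Q(z,v)=c\beta+O(\eps)$, we conclude that $Q(e+bz,e')/\beta$ is almost rational.

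Next, $f=e'+b'v$ is a crossing of $z$ on $Z_v$, of length $\lesssim|z|$. So its coordinates in the basis $(\tilde w,u)$ belong to a finite set. They are rational, because $z$ is a rational vector and $f$ and $f+z$ have rational directions. By \eqref{eq:mixed}, $Q(e,f)/\beta$ is almost rational.

Write $A=A(v)$. We have $Q=A\ip\cdot\cdot$ on $U_v$ and $Q=(1-A)\ip\cdot\cdot$ on $W_v$. By \eqref{eq:area}, $b\ip zf=-b'\ip ve$. Therefore
\begin{align*}
Q(e+bz,e')&=Q(e,f)-b'Q(e,v)+bQ(z,f)-bb'Q(z,v)\\
&=Q(e,f)+b'\ip ve(2A-1)-bb'c\beta+O(\eps).
\end{align*}
It follows that
\begin{equation}\label{eq:fifth}
b'\ip ve\,\frac{2A-1}\beta-bb'c\quad\text{is almost rational.}
\end{equation}

\emph{Step 4: $\M$ is arithmetic.} Two of the test children $\tilde w+cu$ have the same pair $(b,b')$ and different values of $c$. Subtracting the two instances of \eqref{eq:fifth} shows that $bb'$ is almost rational. This number belongs to a fixed finite set, and $\eps\delta^{-C}$ is arbitrarily small. So $bb'\in\Q$, and Lemma~\ref{lem:arith} applies.

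\emph{Step 5: approximation of $\alpha$.} Since $\M$ is arithmetic, $b$, $b'$ and $\ip ve$ are rational. As $b'\ne0$, \eqref{eq:fifth} shows that $(2A-1)/\beta$ is almost rational. The form
\[
B=\beta^{-1}\big(Q-A\ip\cdot\cdot\big)
\]
vanishes on $(v,e)$ and equals $\ip{\tilde w}u(1-2A)/\beta$ on $(\tilde w,u)$. Together with \eqref{eq:mixed}, this shows that $B$ is almost rational on every pair of vectors from the basis $v,e,\tilde w,u$.

These four vectors lie in $\Lambda$ and have norm $\lesssim|v|/\delta$ in $V$. Their Gram matrix for $\ip\cdot\cdot$ belongs to a finite set. Pairing with them, we see that the elements of a fixed basis of $\Lambda$ have coordinates of size $\lesssim|v|/\delta$ with bounded denominators. Hence $[B]=\beta^{-1}\xi(1,\alpha)$ is within $O(\eps\delta^{-C}|v|^2)=O(\eps|v|^3)$ of $D^{-1}\mathfrak L$.

If $\eps|v|^3\ge1$, then (ii) is clear. Otherwise there is an integer $q$ with $1\le q\lesssim1/\delta$ and $\|q\alpha\|\lesssim\eps|v|^3$. In both cases (ii) holds for a core that realizes $\eps$.
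\end{proof}

\section{Hausdorff dimension $1/2$}\label{s:half}
We assume that $\M$ is not arithmetic, or that it is arithmetic and \eqref{eq:PM} holds.

\subsection{The tree}
Put $\delta_i=2^{-i}$ and fix a large integer $i_0$. Let $I$ be an open subinterval of $[\delta_{i_0},2\delta_{i_0}]$. Consider the surfaces of area one having a splitting with cost in $I$ and with both classes of area between $0.49$ and $0.51$. By \eqref{eq:area} they form a nonempty open $\SL(2,\R)$-invariant set. By Lemma~\ref{lem:dense}, this set contains $X$. Varying $I$, we find infinitely many such splittings on $X$. Choose one of them, $(u_0,v_0)$, with $|u_0|\le|v_0|$ and $|v_0|$ very large. The core $v_0$ is the root of the tree.

Each branch passes through phases $i=i_0,i_0+1,\dots$. Phase $i$ begins with a step $(u,v)$ of level $\delta=\delta_i$ and has three parts.
\begin{itemize}
\item[(a)] Follow the path of at most three test children given by Proposition~\ref{prop:test}. These vertices have one child each.
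\item[(b)] While the current core is blocked at level $\delta$, give it the children from Lemma~\ref{lem:liou}.
\item[(c)] When the current core is not blocked, give it the children from Lemma~\ref{lem:dio}. Each of them begins phase $i+1$.
\end{itemize}

The constants in Lemma~\ref{lem:dio} do not depend on $K$, so all phases begin with the same value of $K$. In part (b) the cost changes by a total of $O(|v|^{-2\eta})$, which is negligible compared with $\delta$. So only finitely many values of $K$ occur.

Each step in (b) or (c) raises the length at least to the power $1+\eta$, while $\delta$ is halved only once in each phase. Hence the second condition of \eqref{eq:standing} persists if $|v_0|$ is large. The condition on areas is checked in the next lemma.

\begin{lemma}\label{lem:cost}
If $i_0$ is large, the construction continues indefinitely and every phase is finite. Along each branch the sum of the costs is at most a quantity that tends to $0$ as $i_0\to\infty$.
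\end{lemma}
\begin{proof}
If $\M$ is not arithmetic, part (b) is empty by Proposition~\ref{prop:test}. The total cost is then $\lesssim\sum_{i\ge i_0}\delta_i$.

If $\M$ is arithmetic, define $k=k(i)$ by $q_k\le C/\delta_i<q_{k+1}$, with $C$ as in Proposition~\ref{prop:test}. Suppose that part (b) of phase $i$ visits the blocked cores $z_0,\dots,z_J$. By that proposition and \eqref{eq:best}, $\eps(z_0)\gtrsim|z_0|^{-3}/q_{k+1}$. Lemma~\ref{lem:liou} and $\eps(z_J)\le1$ give
\[
|z_0|^{(1+\eta)^J}\le|z_J|\le\frac{|z_0|}{\eps(z_0)}\lesssim|z_0|^4q_{k+1}.
\]
Hence $J\lesssim_\eta\log\log q_{k+1}$, and the total cost is
\[
\lesssim_\eta\ \sum_{i\ge i_0}\delta_i\log\log q_{k(i)+1}.
\]
The $\delta_i$ with $k(i)=k$ have sum at most $2C/q_k$. So this is the tail of a convergent series, by \eqref{eq:PM}.

By \eqref{eq:area}, a step $(v,z)$ satisfies $A(z)=1-A(v)-O(|Q(v,z)|)$. For large $i_0$, induction along the branch therefore keeps all areas in $[\frac13,\frac23]$, as required.
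\end{proof}

\subsection{The Cantor set}
The angle between a vertex $v$ and its child $z$ is $\asymp|Q(v,z)|/(|v||z|)$, and lengths grow at least geometrically. So the directions along each branch converge. Moreover, the limit directions of the branches through $z$ are within $O(\delta_{i_0}|z|^{-2})$ of the direction of $z$. Let $F$ be the set of all limit directions.

\begin{lemma}\label{lem:NE}
$F\subset\NE(X)$.
\end{lemma}
\begin{proof}
This is the argument of Masur and Smillie \cite{MS}. Along a branch $v_0,v_1,\dots$, let $B_j$ be $\C_{v_j}$ for even $j$ and the complement of $\C_{v_j}$ for odd $j$. Then $B_j$ is invariant under the flow in the direction of $v_j$. By \eqref{eq:area}, $\Area(B_j\triangle B_{j+1})\lesssim|Q(v_j,v_{j+1})|$.

By Lemma~\ref{lem:cost}, the sets $B_j$ converge in measure to a set $B$ whose area lies in $[\frac13,\frac23]$. For each fixed time, the unitary operators of the flows depend strongly continuously on the direction. So $B$ is invariant under the flow in the limit direction.
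\end{proof}

\begin{lemma}\label{lem:dim}
$\Hdim F\ge(1-\eta)/(2+6\eta)$.
\end{lemma}
\begin{proof}
Distinct children $z,z'$ of a vertex $v$ are non-parallel elements of $\Pi_v$ with $|z|\asymp|z'|\lesssim|v|^{1+3\eta}$. By (L1), the angle between them is $\gtrsim|z|^{-2}$. Since $\delta_{i_0}$ is small, any two limit directions arising from different children of $v$ are at distance $\gtrsim|v|^{-2-6\eta}$.

Define a probability measure on the branches, and so on $F$, by dividing the mass of each vertex equally among its children. In each of (a), (b) and (c), a vertex $v$ at level $\delta$ has $\gtrsim\delta|z|/|v|$ children, where $z$ is any one of them.

Among any four consecutive steps, at least one is of kind (b) or (c). So a vertex $v$ has $n=O(\log\log|v|)$ ancestors, and their levels are at least $2^{-i_0-n}$. Here and below the constants may depend on the tree. The mass of $v$ is therefore at most
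\[
\frac{|v_0|}{|v|}\big(C2^{i_0+n}\big)^n\lesssim|v|^{-1+\eta}.
\]
In particular the measure has no atoms.

Let $I$ be an arc containing at least two points of $F$, and let $v$ be the last vertex common to all branches whose limit lies in $I$. Then $|I|\gtrsim|v|^{-2-6\eta}$. So the mass of $I$ is $\lesssim|v|^{-1+\eta}\lesssim|I|^{(1-\eta)/(2+6\eta)}$. The mass distribution principle completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:nonarith} and \ref{thm:arith}]
Let $\eta\to0$ in Lemmas~\ref{lem:NE} and \ref{lem:dim}, and use \eqref{eq:masur}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
We have $\NUE(\mathfrak q)\subset\NUE(X)$. So $\NUE(\mathfrak q)$ has dimension at most $\frac12$, and it is countable if $X$ is a lattice surface. If $X$ is not a lattice surface and \eqref{eq:PM} fails, Theorem~\ref{thm:zero} gives dimension $0$.

Suppose that \eqref{eq:PM} holds. The involution $\tau$ acts on $V$ by $-1$, so it preserves every class of cylinders. The invariant set $B$ in Lemma~\ref{lem:NE} is therefore $\tau$-invariant and descends to $\mathfrak q$. Hence $F\subset\NE(\mathfrak q)$, and Lemma~\ref{lem:dim} gives dimension $\frac12$.
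\end{proof}

\end{document}
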